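\documentclass[secnumarabic,amssymb,amsmath,aps,prd,onecolumn]{revtex4}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\zb}{\bar\zeta}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}

\begin{document}

\title{How every small vacuum deformation of Kerr breaks a resonant torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Birkhoff chains, on which the plateau criterion for
extreme-mass-ratio inspirals is based, characterize a spinning Kerr spacetime
among its stationary, axisymmetric, asymptotically flat vacuum neighbors. If an
exact solution of this kind is close to Kerr, with $0<|a|<M$, and none of its
resonant tori is broken, then it is Kerr. Infinitely many mass and current
multipoles may be varied at once. We also show that every nontrivial deformation
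breaks infinitely many resonances already at first order, and so creates islands
with a constant ratio of frequencies. For deformations made of finitely many
multipolar modes, an explicit condition on the Kerr torus guarantees that it is
broken. This condition covers the strong resonances $1/2$ and $2/3$ at every
such spin. The proofs are analytic and use no expansion in the spin.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

LISA is expected to follow an extreme-mass-ratio inspiral (EMRI) for so many
cycles that the multipoles of the central object could be read off the signal
\cite{Ryan}. Apostolatos, Lukes-Gerakopoulos and Contopoulos \cite{ALC,LAC}
proposed a qualitative test of whether this object is a Kerr black hole. Kerr
geodesics are integrable \cite{Carter}. If a deformation turns a resonant torus
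into a chain of islands, the ratio of the radial to the polar frequency shows a
plateau while the orbit stays in the chain. These authors found the chains $2/3$
and $1/2$ numerically in a Manko-Novikov (MN) metric \cite{MN,Gair}, and argued
that the effect should be generic.

The Poincar\'e-Birkhoff theorem does not establish this, since it allows a
resonant torus to survive intact. All tori do survive in suitable non-vacuum
deformations of Kerr \cite{Joh}. In Newtonian gravity they survive even in
vacuum, when infinitely many multipoles are tuned to each other \cite{Will}. The
question is thus whether some tuning of the multipoles of a relativistic vacuum
field can hide it from the test. Markakis \cite{Mark} has put forward evidence
for the conjecture that Kerr is the only integrable case.

Later work has added numerical examples \cite{DK,Xu} and a theory of resonance
crossing that takes the strength of the resonance as its input \cite{LW,Pan}. The
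analytic results known to us concern special cases. Flanagan and Hinderer
\cite{FH} excluded a Carter-type constant, under smoothness assumptions, for
single multipoles added to Schwarzschild. One Zipoy-Voorhees metric has no
additional integral of degree up to six in the momenta \cite{KM}, and no
meromorphic one \cite{MPS}. Ramond \cite{Ram} has excluded a polynomial
deformation of the Carter constant for a tidally deformed body moving in Kerr.
Martinusi \cite{Mar} has related the loss of separability to the splitting of
separatrices. None of these results treats arbitrary multipoles of a spinning
central object.

In this paper we show that near Kerr no such tuning exists. This proves a local
form of the conjecture, with integrability understood as the survival of the
resonant tori, which is the property that the plateau criterion probes. We first
treat finitely many multipolar modes at first order, then infinitely many, and
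finally the exact solutions. The last step borrows its strategy from the work of
Avila, De Simoi and Kaloshin \cite{ADK} and of Kaloshin and Sorrentino \cite{KS}
on the Birkhoff conjecture for billiards: the survival of the tori forces the
deformation to be of higher order than itself. We also rely on metric
reconstruction from a Hertz potential \cite{CCK}, whose stationary axisymmetric
form has been studied by Linet \cite{Linet} and by Kofro\v{n} and
Kotla\v{r}\'{\i}k \cite{KK}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Resonances in a general non-Kerr vacuum spacetime}
\label{sec:2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use geometric units with $M=1$, and fix the spin $0<a<1$. We write
$\sigma=\sqrt{1-a^2}$, $r_\pm=1\pm\sigma$, and
\be
\Delta=r^2-2r+a^2,\quad S=1-z^2,\quad \zeta=r-iaz,\quad \zb=r+iaz,\quad
\Sigma=\zeta\zb .
\ee
A stationary, axisymmetric, asymptotically flat vacuum metric has the form
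\be
ds^2=-f(dt-\omega\,d\phi)^2+f^{-1}\left[e^{2\gamma}(d\rho^2+dZ^2)
+\rho^2d\phi^2\right].
\label{WLP}
\ee
We define $r,z$ by $\rho^2=\Delta S$ and $Z=(r-1)z$. In Kerr they are the
Boyer-Lindquist $r$ and $\cos\theta$. The metric is determined by the axis values
of the Ernst potential ${\cal E}=f+i\chi$, where
$\chi_{,Z}=f^2\omega_{,\rho}/\rho$ \cite{Ernst,FHP}. As usual in multipole theory
(cf.\ \cite{BS}), these values are taken to be analytic at $Z=\infty$. For unit
mass, spin $a$, and a suitable origin of $Z$, they can be written uniquely as
\be
{\cal E}|_{z=1}=1-\frac{2}{r+ia+F(r)},\qquad F(\infty)=0 .
\label{axis}
\ee
The complex function $F$ contains all the deviations of the multipoles from their
Kerr values, and $F=0$ is Kerr. We need the exact metric only outside a large
sphere, so nothing is assumed about a horizon.

{\it Multipolar modes.} Let
\be
r=1+\frac{\sigma}{2}(v^{-1}+v),\quad b=\sqrt\Delta=\frac{\sigma}{2}(v^{-1}-v),
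\quad z=\frac{y+y^{-1}}2,\quad c=\sqrt{-S}=\frac{y-y^{-1}}2 ,
\ee
with $|v|<1$. For $l\ge2$ we define
\be
R_l=v^{l-1}\,{}_2F_1\!\left(-\tfrac32,l-1;l+\tfrac32;v^2\right),\qquad
Y_l=y^{l+2}\,{}_2F_1\!\left(-\tfrac32,-l-2;\tfrac12-l;y^{-2}\right).
\ee
In terms of Legendre functions, $R_l\propto\Delta^2{\sf Q}_l''((r-1)/\sigma)$,
$R_l''\propto{\sf Q}_l((r-1)/\sigma)$, and $Y_l\propto S^2{\sf P}_l''(z)$. They
obey
\be
\Delta R_l''-\Delta'R_l'=(l-1)(l+2)R_l,\qquad SY_l''-S'Y_l'=-(l-1)(l+2)Y_l .
\label{ode}
\ee
The series show that, uniformly for $|v|$ and $|y|^{-1}$ bounded away from $1$,
\be
R_l=v^{l-1}\left[(1-v^2)^{3/2}+O(1/l)\right],\qquad
Y_l=y^{l+2}\left[(1-y^{-2})^{3/2}+O(1/l)\right].
\label{large}
\ee
Let $\eta_l$ be the value of $Y_l/S^2$ at $z=1$; it grows like $l^{5/2}$.
Neumann's expansion \cite{WW} of $F''$ in the ${\sf Q}_l$ gives
\be
F=4\sum_{l\ge2}F_l\,\eta_lR_l(r),\qquad
\|F\|_\beta\equiv\sup_l|F_l|\beta^{-l}<\infty\quad\hbox{for some }\beta>1 .
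\ee
If $F$ is small on a fixed complex neighborhood of infinity, then $\|F\|_\beta$
is small for a fixed $\beta$. The real and imaginary parts of $F_l$ are modes of
mass and current type. We put $F_l^{(k)}=[F_l+(-1)^{l+k}\bar F_l]/2$, so that
$F^{(0)}$ and $F^{(1)}$ are the even and odd parts of the deformation under
equatorial reflection.

{\it Geodesics.} A particle of unit mass, energy $E$ and axial angular momentum
$L$ moves on the zero level of the Hamiltonian
$(\Delta p_r^2+Sp_z^2-\cJ)/2$, where
\be
\cJ=\left[(r-1)^2-\sigma^2z^2\right]e^{2\gamma}
\left[\frac{E^2}{f^2}-\frac1f-\frac{(L-\omega E)^2}{\Delta S}\right].
\label{J}
\ee
A dot denotes the derivative with respect to the corresponding parameter
$\lambda$, which in Kerr is Mino time \cite{Mino}. We split
$\cJ=P^2/\Delta-T^2/S-\Sigma+\cJ_1$, with $P=E(r^2+a^2)-aL$ and $T=aES-L$, so that
$\cJ_1=0$ in Kerr. Let
\be
K=\frac{\dot z^2+T^2}{S}+a^2z^2=Q+(L-aE)^2,\quad \cR=P^2-\Delta(r^2+K),\quad
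{\cal Z}=S(K-a^2z^2)-T^2 .
\ee
With $u=1/r$, the exact equations of motion are $\dot z^2={\cal Z}$,
$\dot u^2=u^4(\cR+\Delta\cJ_1)$, and
\be
\dot K=\dot z\,\partial_z\cJ_1,\qquad
2\ddot u=\partial_u\left[u^4(\cR+\Delta\cJ_1)\right],\qquad
2\ddot z=\partial_z{\cal Z}+S\,\partial_z\cJ_1 .
\label{eom}
\ee
They are regular at $u=0$ (see Sec.~\ref{sec:6}). Thus everything below extends
continuously to the marginally bound orbits $E=1$.

A bound Kerr torus has $0<E<1$ and $Q>0$, and $r$ oscillates between two simple
roots $r_1>r_2>r_+$ of $\cR$. We use the phases $q=\Upsilon_r\lambda$ and
$\psi=\Upsilon_z\lambda+\psi_0$, which vanish at the periastron and at the
maximum of $z$ respectively. The rotation number is $\nu=\Upsilon_r/\Upsilon_z$.
We speak of a {\it twist} torus if $\partial\nu/\partial Q\neq0$ at fixed $E,L$.

{\it Broken tori.} Consider a twist torus with $\nu=k/n$ and $L\ne0$, and a
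slightly deformed metric. Start an orbit at a periastron with polar phase
$\psi_0$, and follow it for $n$ radial oscillations. By the twist, there is a
unique nearby initial value $K(\psi_0)$ for which $\psi$ advances by exactly
$2\pi k$. We call the net change of $K$ along this orbit the {\it kick}
$\cK(\psi_0)$. If $\cK\equiv0$, the torus survives as a family of periodic
orbits. Otherwise we call it {\it broken}.

The kick is analytic in $\psi_0$. It has zeros, because the curve $K(\psi_0)$ and
its image enclose equal areas in the $(z,p_z)$ plane. A broken torus is therefore
replaced by a finite, nonzero number of periodic orbits, which form the Birkhoff
chain.

For a metric perturbation $\epsilon h_{\mu\nu}$ we have
$\cJ_1=\epsilon\Sigma h+O(\epsilon^2)$, where $h$ denotes $h_{\mu\nu}$ contracted
twice with the four-velocity. By (\ref{eom}),
\be
\cK=2\pi k\,\epsilon\,W'(\psi_0)+O(\epsilon^2),\qquad
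W(\psi_0)=\langle\Sigma h\rangle ,
\label{mel}
\ee
where the average is taken in $\lambda$ over the closed Kerr orbit. This is the
usual Poincar\'e-Melnikov function. A stationary axisymmetric gauge
transformation adds a total derivative to $\Sigma h$ and does not change $W$. We
say that the torus is {\it broken at first order} if $W$ is not constant.

In that case there are islands, by the following standard argument. Rescale the
deviation of $K$ from its resonant value by $\sqrt{|\epsilon|}$. Up to
$O(\epsilon)$, the $n$-th return map is then the flow, over a time
$\sqrt{|\epsilon|}$, of a pendulum whose potential is proportional to $W$. The
period in a well of this potential is unbounded, and hence not constant. Moser's
small-twist theorem \cite{Moser} gives invariant curves in the well for all small
$\epsilon\ne0$. They bound islands with a width of order $\sqrt{|\epsilon|}$, in
which every orbit has rotation number exactly $k/n$. This is the plateau.

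{\it The resonant sheets.} At $E=1$ let $\Lambda^2=L^2+Q$. Then
\be
{\cal Z}=\Lambda^2S-L^2,\qquad \cR=\Gamma-\Lambda^2\Delta,\qquad
\Gamma=2r(r^2+a^2)-4aLr+a^2L^2 ,
\label{marg}
\ee
so that $\Upsilon_z=\Lambda$ and $z=(1-L^2/\Lambda^2)^{1/2}\cos\psi$. Deforming
the radial cycle to a circle that separates $r_2$ from the smaller roots of
$\cR$, we find
\be
\frac1\nu=\oint\frac{dr}{2\pi i\sqrt{\Delta-\Gamma/\Lambda^2}}
=\sum_{j\ge0}\binom{2j}{j}\frac{1}{(4\Lambda^2)^{j}}
\oint\frac{\Gamma^j\,dr}{2\pi i\,\Delta^{j+1/2}}
=1+\frac3{\Lambda^2}+O(\Lambda^{-4}).
\label{nu}
\ee
For fixed $L$ the series converges at large $\Lambda$. For $L=0$ it converges all
the way to the separatrix, because on the circle
$|\Gamma/\Delta|\le\Gamma(|r|)/\Delta(|r|)<\Lambda^2$. Its coefficients are then
positive, since $r_\pm>0$, and its sum diverges at the separatrix.

Hence every $\nu\in(0,1)$ occurs exactly once at $E=1$, $L=0$, and with nonzero
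twist. The bound twist tori with this $\nu$ form an analytic surface. We call
${\cal S}_\nu$ the connected sheet of this surface that reaches $E=1$, $L=0$. We
can now state our results.

\medskip
{\bf Result 1.} {\it Let $\nu=k/n\in(0,1)$ be in lowest terms. Almost every torus
of ${\cal S}_\nu$ has the following property. It is broken at first order by every
$F$ with finitely many nonzero $F_l$, provided that $F\neq0$ if $k$ is odd, and
$F^{(0)}\ne0$ if $k$ is even.}

\medskip
{\bf Result 2.} {\it Every $F\neq0$ breaks at first order bound twist tori with
infinitely many different rotation numbers.}

\medskip
{\bf Result 3.} {\it For every $0<a<1$ and $\beta_0>1$ there is a $\delta>0$ such
that every exact solution (\ref{WLP}), (\ref{axis}) with
$0<\|F\|_{\beta_0}<\delta$ has a broken bound resonant torus.}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kicks due to a multipolar mode}
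\label{sec:3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a vector $e^\mu$ define
\be
U=-e^t+aSe^\phi+\Sigma e^r/\Delta,\qquad
V=iae^t-i(r^2+a^2)e^\phi+\Sigma e^z/S,\qquad B=V+iaU .
\ee
The first two are proportional to its products with the Kinnersley vectors
$l^\mu$ and $m^\mu$. For the four-velocity, $U=(\dot r-P)/\Delta$ and
$V=(\dot z+iT)/S$. Let $X=V\partial_r-U\partial_z$ and
$\cN=\partial_z+ia\partial_r$. These operators are understood not to act on $U,V$.

The reconstruction theorem of \cite{CCK}, for a stationary axisymmetric Hertz
potential $\Phi/S$ in the ingoing radiation gauge, takes the following form. If
\be
\Delta\Phi_{,rr}+S\Phi_{,zz}=\Delta'\Phi_{,r}+S'\Phi_{,z},
\label{teuk}
\ee
then a solution of the linearized vacuum equations is given by
\be
\Sigma\,h_{\mu\nu}e^\mu e^\nu=-{\rm Re}\,I,\qquad
I=\frac{\zeta X^2\Phi-2BX\Phi}{\zb}+\frac{2\zeta\,UV\,\cN\Phi}{\zb^2}.
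\label{I}
\ee
By (\ref{ode}) we may take $\Phi=\sum_lF_lR_lY_l$.

Let us check that this is the linearization of (\ref{axis}). The perturbation is
regular on the axis, and a stationary axisymmetric gauge transformation brings it
to the form (\ref{WLP}) (see \cite{KK}). Along the axis, $Z$ is an affine
parameter of the null geodesic of unit energy. So is $r$ in the radiation gauge,
since $h_{\mu\nu}l^\nu=0$. Thus we still have $r=Z+1$ there. Moreover
$f=-g_{tt}$, and $d\chi/dZ=2\lim g_{t\phi}/g_{\phi\phi}$ on the axis.

Near $z=1$ we have $\Phi=S^2F/4+O(S^3)$, and the components of the quadratic form
$I$ are
\be
I_{tt}=2\Sigma F/\zb^2+O(S),\qquad
I_{t\phi}=iS\Sigma^2\,\partial_r(F/\zb^2)+O(S^2),\qquad I_{\phi\phi}=O(S^2).
\ee
Since $g_{\phi\phi}=\Sigma S+O(S^2)$, we get $\delta{\cal E}=2F/(r+ia)^2$, as
required. The axis values determine a regular solution of the linearized Ernst
equation, so (\ref{I}) is the first-order deformation defined by $F$.

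{\it Separation of the integrand.} The denominators in (\ref{I}) couple $r$ and
$z$, but they can be removed. Let
\be
\cM=X^2-2EX\cN+\cN^2=m_1\partial_r^2+2m_2\partial_r\partial_z+m_3\partial_z^2 ,
\ee
where $m_1=V^2-2iaEV-a^2$, $m_2=ia(1+EU)-V(E+U)$, and $m_3=U^2+2EU+1$. We claim
that along every timelike Kerr geodesic
\be
I=\frac{d}{d\lambda}\left(\frac{2B\,\cN\Phi}{\zb}\right)+\tilde I,\qquad
\tilde I=\zeta\cM\Phi-X^2\Phi-2B(X-E\cN)\Phi .
\label{sep}
\ee

The geodesic equations read
\be
\Delta U^2+2PU+r^2+K=0,\qquad SV^2-2iTV-K+a^2z^2=0 .
\label{UV}
\ee
Their derivatives give $\dot U=U^2-rm_3$ and $\dot V=zm_1$. Their sum, with
$P=aT+E\Sigma$, gives $2iTB=\Delta U^2+SV^2+\Sigma(1+2EU)$. We insert this in
$\dot r=\Delta U+P$ and $\dot z=SV-iT$, and use $\Delta-a^2S=\Sigma-2r$, to obtain
\begin{align}
2iaB\dot r&=\Delta B^2+2rV^2-\Sigma m_1,\nonumber\\
B(\dot r+ia\dot z)&=-2rUV-\Sigma m_2,\\
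2B\dot z&=SB^2+2rU^2-\Sigma m_3 .\nonumber
\end{align}
Together with (\ref{teuk}) these imply
$2B\,d(\cN\Phi)/d\lambda=B^2(\Delta'\Phi_{,r}+S'\Phi_{,z})+2rX^2\Phi-\Sigma\cM\Phi$.
Since $2r=\zeta+\zb$, the difference between $I$ and the total derivative in
(\ref{sep}) is
\be
\zeta\cM\Phi-X^2\Phi-\frac2{\zb}\left\{BX\Phi+B^2[(r-1)\Phi_{,r}-z\Phi_{,z}]
+(\dot B+UV+\zeta m_2)\cN\Phi\right\}.
\ee
Finally, $\dot B+UV+\zeta m_2=B[(1-r)U+zV-E\zb]$. The braces therefore equal
$B\zb(X-E\cN)\Phi$, which proves (\ref{sep}).

Let $\tilde I_l$ be $\tilde I$ for $\Phi=R_lY_l$. The reflection
$\psi\to\psi+\pi$ maps it to $(-1)^l$ times its complex conjugate. Hence, for any
integers with $n\Upsilon_r=k\Upsilon_z$, the coefficient of $e^{ik\psi_0}$ in $W$ is
\be
W_k=-\sum_lF_l^{(k)}A_l(n,k),\qquad
A_l(n,k)=\oint\!\!\oint\frac{dq\,d\psi}{4\pi^2}\,\tilde I_l\,e^{i(nq-k\psi)} .
\label{Wk}
\ee

Each $\tilde I_l$ is a finite sum of products of a radial and a polar factor. The
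radial factors are regular at $r=\infty$, because $U$ and $rR_l$ are, so they are
singular only at $r=r_\pm$. The polar factors are polynomials in $z$ and
$\dot z$, because $Y_l$ contains $S^2$.

As $z\to\infty$, $V$ stays bounded, while (\ref{UV}) gives
$Sm_1=K-a^2-2iLV$, so $m_1=O(z^{-2})$. Thus all polar factors are $O(z^{l+2})$,
and the one that multiplies $R_l''$ is $-V^2Y_l+O(z^{l+1})$. In particular, at
$E=1$ they are trigonometric polynomials in $\psi$, and
\be
A_l(n,k)=0\qquad\hbox{for } l<k-2\quad(E=1).
\label{tri}
\ee

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Birkhoff chains due to finitely many modes}
\label{sec:4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Since $\cR(r_\pm)=P(r_\pm)^2$ and $\cR(0)=-a^2Q$, the two remaining roots of $\cR$
satisfy $0<r_4\le r_-<r_+\le r_3<r_2$. The elliptic function $r(q)$ oscillates
between $r_3$ and $r_4$ on a line ${\rm Im}\,q=h_r>0$, and it avoids $[r_4,r_3]$
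between that line and the real axis. On the line it equals $r_+$ at
${\rm Re}\,q=\pm q_+$ and $r_-$ at ${\rm Re}\,q=\pm q_-$, where
$0\le q_+<q_-\le\pi$.

We first show that any bound torus with $\nu=k/n$ and $L\neq0$ has nonconstant
$W$ for all the deformations of Result 1, provided that
\be
(2E^2-1)\,\sin(2nq_+)\,\sin n(q_++q_-)\,\sin n(q_+-q_-)\neq0 .
\label{cond}
\ee

Consider the harmonics $W_{jk}$ as $j\to\infty$ in steps of two. Choose the parity
of $j$ so that $F^{(jk)}\ne0$, which the hypothesis allows. Let $l$ be the largest
index with $F_l^{(jk)}\neq0$. We evaluate (\ref{Wk}) by shifting each contour to
the nearest singularities.

The polar singularities are the two simple poles of $z(\psi)$ at
$\psi=\pm\pi/2-ih_z$. A pole of order $s$ in a polar factor contributes a
polynomial of degree $s-1$ in $j$. At each of the four radial singularities, with
local coordinate $t$, a radial factor is a meromorphic function plus a holomorphic
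multiple of $\log t$. A term $t^s\log t$ contributes at order $j^{-s-1}$.
Therefore
\be
i^{jk}e^{j(nh_r+kh_z)}\,W_{jk}
=\sum_{q_*\in\{\pm q_+,\pm q_-\}}e^{ijnq_*}\,\Pi_{q_*}(j)+o(1),
\label{exp}
\ee
where the $\Pi_{q_*}$ are polynomials.

By (\ref{cond}), $q_+\neq0$, and hence $P(r_+)\ne0$. At one of the two points over
$r_+$ we have $\dot r=P$, so $U$ is regular there. The only singularities at this
point are those of $R_l''$, $R_l'$ and $R_l$, which begin with $\log t$, $t\log t$
and $t^2\log t$ respectively. The highest power of $j$ thus comes from the term
$-V^2R_l''Y_l$ alone, and it is $j^{-1}j^{l+1}=j^l$. Lower modes give lower powers.

At the poles of $z$ we have $m_1=0$, so $V=iae^{\pm i\vartheta}$ with
$\cos\vartheta=E$. The sign is opposite at the two poles, which are interchanged
by $z\to-z$. The coefficient of $j^l$ is therefore a nonzero multiple of
\be
F_l^{(jk)}\left[e^{2i\vartheta}+(-1)^{l+jk}e^{-2i\vartheta}\right].
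\ee
The bracket is either $2(2E^2-1)$ or $4iE\sqrt{1-E^2}$, so it does not vanish. By
(\ref{cond}), the value of $e^{2inq_*}$ at our point differs from its values at
the other three. The other terms of (\ref{exp}) thus cannot cancel this one, and
$W_{jk}\neq0$ for infinitely many $j$.

{\it The exceptional tori.} It remains to show that (\ref{cond}) holds almost
everywhere on ${\cal S}_\nu$. The sheet is locally a graph over $(E,L)$, so the
conditions $2E^2=1$ and $L=0$ define null sets. The square of the product of sines
is a polynomial in $\cos q_\pm$, and hence is analytic on the sheet. It suffices to
show that it does not vanish identically on the boundary arc $E=1$, $Q=Q_\nu(L)$
through $L=0$.

The product vanishes when the point $(r_+,P(r_+))$ of the cubic $\dot r^2=\cR$
differs from one of the other three points over $r_\pm$ by a point of order
dividing $2n$. This is an algebraic condition on $(L,Q)$, and it does not hold
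identically. Indeed, for $L=0$ and $\Lambda\to\infty$ we have
$\Upsilon_r\sim\Lambda$, $P(r_\pm)=2r_\pm$, and $|\ddot r|\sim\sigma\Lambda^2$
near $r_\pm$. Hence
\be
q_+\sim\frac{2r_+}{\sigma\Lambda},\qquad\pi-q_-\sim\frac{2r_-}{\sigma\Lambda},
\ee
and all three sines are small but nonzero.

If the whole arc were exceptional, $Q_\nu(L)$ would therefore be an algebraic
function. In terms of the complete elliptic integral ${\bf K}$, the resonance
condition reads
\be
{\bf K}(m)=\frac{\pi\sqrt{2(r_2-r_4)}}{2\nu\Lambda},\qquad
m=\frac{r_3-r_4}{r_2-r_4}.
\ee
Since ${\bf K}$ is not an algebraic function, $m$ would be constant on the arc, and
so would $(r_2-r_4)/\Lambda^2$. Because $r_2+r_3+r_4=\Lambda^2/2$, all three
ratios $r_i/\Lambda^2$ would be constant.

From $\cR=2r^3-\Lambda^2r^2+2Kr-a^2Q$ we would then get $K=c_1\Lambda^4$ and
$Q=c_2\Lambda^6$ with constant $c_1,c_2$. The relations $K=\Lambda^2+a^2-2aL$ and
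$L^2=\Lambda^2-Q$ now give
$(\Lambda^2+a^2-c_1\Lambda^4)^2=4a^2(\Lambda^2-c_2\Lambda^6)$. This polynomial
equation is nontrivial, as its constant term is $a^4$. It makes $\Lambda$, and
then $L$, constant along the arc, which is absurd. This proves Result 1.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Distant resonances due to infinitely many modes}
\label{sec:5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

An infinite sum has no highest mode, so we need a different argument. Fix a real
$L\ne0$ and an integer $d\ge1$. For large $k$, let $\cT_k(L,d)$ be the torus with
$E=1$ and $\nu=k/(k+d)$. By (\ref{nu}) it is a twist torus, and
$k/\Lambda^2\to\tau\equiv d/3$. We will show that finitely many such sequences
determine all the high modes of $F$.

{\it The limit of large $k$.} We set $n=k+d$ in (\ref{Wk}). We shift the contours
to a small fixed circle $|v|=v_0$ in ${\rm Im}\,q>0$, and to $|y|=2$ in
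${\rm Im}\,\psi<0$. No singularity is crossed. On these circles (\ref{marg}) gives
\be
\dot r=i\Lambda b\left(1-\frac{\Gamma}{\Lambda^2b^2}\right)^{1/2},\qquad
\dot z=i\Lambda c\left(1+\frac{L^2}{\Lambda^2c^2}\right)^{1/2}.
\ee
We integrate $n\,dq=k\Lambda\,dr/\dot r$ and $k\,d\psi=k\Lambda\,dz/\dot z$, using
$dr/b=-dv/v$ and $dz/c=dy/y$. The result is
\be
e^{i(nq-k\psi)}=C_k\,(vy)^{-k}e^{\tau G}\,[1+o(1)],\qquad
G=\frac12\int\frac{\Gamma\,dr}{b^3}-\frac{L^2}{y^2-1},
\label{phase}
\ee
with a constant $C_k\neq0$. We choose the constant of integration so that
\be
G=\frac{\sigma}{2v}-3\log v+O(v)+L\left[\frac{4av}{\sigma}+O(v^2)\right]
-L^2\left[\frac{a^2v^2}{\sigma^2(1-v^2)}+\frac1{y^2-1}\right],
\label{G}
\ee
where the remainders do not depend on $L$. Note that $e^{\tau G}$ is single valued.

For the amplitude, let $N=l+\frac12$, $b'=db/dr$, and $c'=dc/dz$. Equations
(\ref{large}) and (\ref{ode}) give
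\begin{align}
bR_l'/R_l&=-N+\tfrac32b'+O(1/l),& b^2R_l''/R_l&=N^2-2Nb'+O(1),\nonumber\\
cY_l'/Y_l&=N+\tfrac32c'+O(1/l),& c^2Y_l''/Y_l&=N^2+2Nc'+O(1).
\end{align}
Also $bU=i\Lambda-P/b+O(1/\Lambda)$ and $-cV=i\Lambda+iT/c+O(1/\Lambda)$. With
$D_\pm=P/b\pm iT/c$ and $\Phi=R_lY_l$ it follows that
\be
b^2c^2\,X^2\Phi/\Phi=N^2D_+^2+\Lambda^2N(c'-b')
+O(l^2/\Lambda+l\Lambda+\Lambda^2).
\ee
At $E=1$ we have $\cM=(X-\cN)^2$, and $X-\cN$ is $X$ with $U+1$ and $V-ia$ in
place of $U$ and $V$. The same formula therefore holds for $\cM$, with $D_+$
replaced by $D_+-b+iac$. The last term of $\tilde I$ is only
$O(l\Lambda+\Lambda^2)\Phi$.

By (\ref{tri}) we need only $l=k-2+j$ with $j\ge0$. For fixed $j$ we conclude that
\be
\frac{A_{k-2+j}}{k^2C_k}\to\alpha_j
=\oint\frac{dv}{2\pi iv}\oint\frac{dy}{2\pi iy}\,(vy)^j\,H\,e^{\tau G},
\ee
where
\begin{align}
H&=\frac{(1-v^2)^{3/2}(1-y^{-2})^{3/2}}{v^3b^2c^2}
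\left[H_0+\frac{(\zeta-1)(c'-b')}{\tau}\right],\nonumber\\
H_0&=\zeta(D_+-b+iac)^2-D_+^2 .
\end{align}
The same estimates bound $|A_{k-2+j}/k^2C_k|$ by a constant times
$(1+j)^2(2v_0)^j$, uniformly in $j$ and in large $k$. Since $v_0$ is arbitrarily
small, dominated convergence gives, for every $\beta$,
\be
\hat W_k\equiv-\frac{W_k}{k^2C_k}
=\sum_{j\ge0}(\alpha_j+\epsilon_{jk})F^{(k)}_{k-2+j},\qquad
\lim_{k\to\infty}\sum_j|\epsilon_{jk}|\beta^j=0 .
\label{lim}
\ee

The function $He^{\tau G}$ is holomorphic in $|y|>1$, including $y=\infty$. Hence
\be
\alpha(w)\equiv\sum_{j\ge0}\alpha_jw^j
=\oint\frac{dv}{2\pi iv}\,\left(He^{\tau G}\right)_{y=1/(vw)} ,
\label{symbol}
\ee
where the contour is any sufficiently small circle. This function is entire in
both $w$ and $L$.

{\it Absence of cancellations.} Write $\alpha(w)=\alpha^e(w^2)+w\alpha^o(w^2)$. We
claim that, for every complex $w$, the vectors $(\alpha^e,\alpha^o)$ obtained from
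all the pairs $(L,d)$ span $\mathbb C^2$.

Suppose that they do not. Then a fixed nontrivial combination of $\alpha(w)$ and
$\alpha(-w)$ vanishes for all $d$ and, by analyticity, for all complex $L$. If
$w=0$, the same holds for a combination of $\alpha(0)$ and $\alpha'(0)$. Since $G$
is even in $w$, this combination is a single integral with exponent $\tau G(v)$.
We evaluate it by Laplace's method as $d\to\infty$.

To find a dominant saddle point, put $v=v_1s$ with a small $v_1>0$. If
$w^2\ne-a^2/\sigma^2$, choose $L$ so that
$-L^2(w^2+a^2/\sigma^2)=\sigma/4v_1^3$. Otherwise choose $L=\sigma^2/8av_1^2$. By
(\ref{G}), as $v_1\to0$ the function $2v_1G/\sigma$ tends to $1/s+s^2/2$ in the
first case, and to $1/s+s$ in the second.

In both cases $s=1$ is a simple critical point of the limit. It is also the unique
maximum of the real part on $|s|=1$, and this maximum is nondegenerate. These
properties persist for small $v_1$, on the circle through the nearby critical
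point $v_*\sim v_1$ of $G$. Laplace's method then forces the $\tau$-independent
part of the combined amplitude to vanish at $v_*$. As $v_1$ varies, this happens
at infinitely many points $v_*$ that accumulate at zero.

On $y=1/(vw)$ we have $dz/c=dr/b$. The condition $G'=0$ is therefore
$\Gamma/b^2+L^2/c^2=0$, which is the first of the relations
\be
D_+D_-=\Sigma,\qquad (b+iac)D_++(b-iac)D_-=2\Sigma .
\label{saddle}
\ee
The second one is the identity $P-aT=\Sigma$. Since $b^2+a^2c^2=\Sigma-2r$, they
imply $\Sigma(D_+-b+iac)^2=2rD_+^2$. Hence $H_0=\Sigma\kappa^2$ at the saddle,
where $\kappa=D_+/\zb$.

Let $w\neq0$. The change $w\to-w$ interchanges $\zeta$ with $\zb$ and $D_+$ with
$D_-$, so it replaces $\kappa$ by $1/\kappa$. With $p_\pm=\sigma\pm ia/w$ we have
\be
2v\zb=p_++2v+O(v^2),\quad 2v\zeta=p_-+2v+O(v^2),\quad
2v(b\pm iac)=p_\pm+O(v^2).
\ee
In particular $\Sigma\ne0$ for small $v\neq0$. A fixed nontrivial combination of
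$\kappa^2$ and $\kappa^{-2}$ vanishes at every $v_*$, so $\kappa$ takes one and
the same nonzero value at infinitely many of them. For this constant,
(\ref{saddle}) becomes an identity between Laurent polynomials in $v$:
\be
\kappa\,\zb\,(b+iac)+\kappa^{-1}\zeta\,(b-iac)=2\zeta\zb .
\ee
Its order $v^{-2}$ gives $p_-=\kappa p_+$. Its order $v^{-1}$ gives
$\kappa p_++p_-/\kappa=2(p_++p_-)$. Together they give $p_++p_-=0$, whereas
$p_++p_-=2\sigma\neq0$.

Now let $w=0$, and put $p=P/b$. The saddle condition is $\Gamma=0$, or
equivalently $(p-b)^2=-2r$. Since $1/c=2vw+O(w^3)$, at the saddle we have
\be
H_0/c^2=a^2+2iavw\,[2p-(p-b)^2]+O(w^2)=a^2+4iavw\,(p+r)+O(w^2).
\ee
The remaining factors of the amplitude are even in $w$. Thus $v(p+r)$ has the same
value at every $v_*$, and $p-b$ agrees there with a fixed rational function of $v$.
The square of that function would be $-2r$, which is impossible because $r$ has a
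simple pole at $v=0$. This proves the claim.

{\it Recovery of the high modes.} Fix $\beta>1$. By compactness there are finitely
many pairs $(L_i,d_i)$ for which the $2\times2$ minors of the matrix with rows
$(\alpha^e_i,\alpha^o_i)$ have no common zero in $|w|\le\beta$. These minors
generate the unit ideal in the ring of functions of $w^2$ that are holomorphic near
this closed disk. By Cramer's rule the ring contains functions $g_i,\tilde g_i$
such that
\be
\sum_ig_i(w^2)\,\alpha_i(w)=1,\qquad\sum_i\tilde g_i(w^2)\,\alpha_i(w)=w .
\ee
Here $\alpha_i(w)$ is (\ref{symbol}) for the pair $(L_i,d_i)$.

We replace $w$ by the shift $F_l\to F_{l+1}$, whose norm is at most $\beta$. The
two identities express $F^{(k)}_{k-2}$ and $F^{(k)}_{k-1}$ through the limiting
sums in (\ref{lim}) for the harmonics $k,k+2,\ldots$, which all have the same
parity. For each parity, take the weighted supremum over $k\ge k_0$. If $k_0$ is
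large, the terms $\epsilon_{jk}$ contribute less than half of the left side and
can be absorbed. Hence, for every sufficiently large $k_0$ and every $F$ with
$\|F\|_\beta<\infty$,
\be
\sup_{l\ge k_0}|F_l|\beta^{-l}\le C\max_i\,\sup_{k\ge k_0}
|\hat W_k(L_i,d_i)|\,\beta^{-k},
\label{high}
\ee
where $C$ does not depend on $F$.

Suppose now that some $F\ne0$ breaks only finitely many resonances at first order.
Each $\cT_k(L_i,d_i)$ is a limit of bound twist tori with the same rotation
number, so $\hat W_k(L_i,d_i)=0$ for large $k$. By (\ref{high}), $F$ has finitely
many modes. But then, by Result 1, it breaks tori with $\nu=k/(k+1)$ for every odd
$k$. This contradiction proves Result 2.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Resonances in the exact spacetimes}
\label{sec:6}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The harmonics used above are extremely small, so the nonlinear terms might in
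principle cancel them. We exclude this by estimating the kick for complex
$\psi_0$. In this section the constants $c_0,C_0,C_1,C_2$ depend at most on $a$.
The constants $C$ may also depend on $\beta$, $L$ and $d$, but not on $k$ or $F$.

{\it The metric in a complex domain.} Let $\beta$ be large. Replace $F$ and
$\bar F$ by $tF$ and $t\bar F$, with $t$ complex and $|t|\,\|F\|_\beta$
sufficiently small. We claim that $\cJ_1$ is holomorphic in $(t,u,z)$, and that
\be
|\cJ_1|\le C(1+|z|)^2\,|t|\,\|F\|_\beta\qquad\hbox{for}\quad
|u|(1+|z|)\le\frac1{C_0\beta}.
\label{domain}
\ee
This is a quantitative form of the known convergence of multipole expansions
\cite{Back}.

Let $x=(\rho^2+Z^2)^{1/2}$, $\mu=Z/x$, and $\xi=(1-{\cal E})/(1+{\cal E})$. The
Ernst equation is
$\nabla^2\xi=-2\bar\xi\,\nabla\xi\cdot\nabla\xi/(1-\xi\bar\xi)$. We treat
$\bar\xi$ as a second unknown that obeys the conjugate equation. On series
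$\xi=\sum_{l<n}\xi_{nl}\,x^{-n}{\sf P}_l(\mu)$ we use the norms
$|\xi|_s=\sum n^s|\xi_{nl}|(4\beta)^{-n}$, with $s=0,1$.

A product ${\sf P}_l{\sf P}_{l'}$ is a convex combination of the ${\sf P}_j$ with
$|l-l'|\le j\le l+l'$. In $(1-\mu^2){\sf P}_l'{\sf P}_{l'}'$ the same coefficients
are multiplied by $[l(l+1)+l'(l'+1)-j(j+1)]/2$, whose modulus is at most
$(l+1)(l'+1)$. Hence $|\cdot|_0$ is submultiplicative, and
$|x^2\nabla\xi\cdot\nabla\xi'|_0\le2|\xi|_1|\xi'|_1$.

The right side of the Ernst equation contains only terms $x^{-n-2}{\sf P}_l$ with
$l\le n-3$. Such a term is the Laplacian of
\be
\frac{x^{-n}({\sf P}_l-{\sf P}_{n-1})}{n(n-1)-l(l+1)} ,
\ee
which vanishes at $\mu=1$. The denominator is at least $2n$, so this inverse has
norm at most $1$ from $|\cdot|_0$ to $|\cdot|_1$.

The axis values $\xi=(Z+ia+tF)^{-1}$ are $O(1/\beta)$ for $|Z|\ge2\beta$. By
Cauchy's estimate their harmonic extension has norm $|\cdot|_1=O(1/\beta)$. The
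contraction principle now gives a solution with the same bound, which is
holomorphic in $t$. Its terms with $n\le2$ do not depend on $t$.

Since $|{\sf P}_l(\mu)|\le(1+2|\mu|)^l$, the solution is holomorphic for
$|x|>16\beta(1+|\mu|)$. There $\xi$ and $x\xi_{,x}$ are $O(1/x)$, while
$\xi_{,\mu}=O(1/x^2)$. The other metric functions follow by integrating
\begin{align}
\omega_{,x}&=(1-\mu^2)f^{-2}\chi_{,\mu},\nonumber\\
x\gamma_{,x}&=\frac{1-\mu^2}{4f^2}\left[x^2{\cal E}_{,x}\bar{\cal E}_{,x}
-(1-\mu^2){\cal E}_{,\mu}\bar{\cal E}_{,\mu}
-\mu x({\cal E}_{,x}\bar{\cal E}_{,\mu}+\bar{\cal E}_{,x}{\cal E}_{,\mu})\right]
\end{align}
from infinity. Thus $\omega=(1-\mu^2)O(1/x)$ and $\gamma=(1-\mu^2)O(1/x^2)$.

We substitute $x^2=(r-1)^2-\sigma^2S$ and $1-\mu^2=\Delta S/x^2$ in (\ref{J}). The
factors $1-\mu^2$ cancel the pole at $S=0$ in $\cJ_1$. So $u^2\cJ_1$ is
holomorphic and bounded on a domain of the form (\ref{domain}). It vanishes at
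$t=0$. It is also $O(u^3)$ at fixed $z$, because the deviations of $f$, $\omega$
and $\gamma$ from Kerr are $O(u^3)$, $O(u^2)$ and $O(u^4)$. The Schwarz lemma in
$u$ and in $t$ gives (\ref{domain}).

{\it The kick in a complex strip.} Put $\varepsilon=\|F\|_\beta$, and consider
$\cT_k(L,d)$ for large $k$. Let $\psi_0$ lie in the strip
\be
e^{|{\rm Im}\,\psi_0|}\le\frac{\Lambda^2}{24C_0\beta}.
\label{strip}
\ee
We use the time $\Lambda\lambda$ and the variables $\hat u=\Lambda^2u$,
$\hat z=ze^{-|{\rm Im}\,\psi_0|}$, $\hat K=K/\Lambda^2$, where $\Lambda$ keeps its
value on $\cT_k$. For $t=0$, Eqs.~(\ref{eom}) become
\be
\hat u''=1-\hat K\hat u+O(1/k),\qquad\hat z''=-\hat K\hat z+O(1/k),\qquad
\hat K'=0 .
\ee
The Kerr orbit has $|\hat u|\le3$, $|\hat z|\le1$ and $\hat K=1+O(1/k)$, and it
closes after the time $2\pi k$.

On a unit neighborhood of this orbit, the Lipschitz constant of the Kerr equations
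is bounded by an absolute constant. By (\ref{strip}), in this neighborhood
$|u|(1+|z|)\le1/2C_0\beta$. By (\ref{domain}) and Cauchy's estimate, the terms
with $\cJ_1$ and their derivatives are bounded there by $C|t|\varepsilon$ times a
fixed power of $k$. Gronwall's inequality shows that these terms, and changes of
the initial $\hat K$, are amplified at most exponentially in $k$, at a rate that
does not depend on $\beta$, $L$ or $d$.

The remaining steps in the definition of the kick are uniformly nondegenerate:
\begin{itemize}
\item[(i)] The initial $\hat u$ is a simple root, near $2$, of the constraint.
\item[(ii)] The final periastron is a simple zero of $\hat u'$, since
$\hat u''\to-1$ there.
\item[(iii)] The final phase is read from the larger of the two exponentials in
$z\propto\cos\psi$, which is of order one in the scaled variables.
\item[(iv)] By (\ref{nu}), the derivative of the Kerr phase advance $2\pi n/\nu$
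with respect to $\hat K$ tends to $-2\pi d$. Rouch\'e's theorem therefore
determines $K(\psi_0)$.
\end{itemize}
It follows that there is a $C_2$ with the following property for all sufficiently
large $k$. The kick $\cK(\psi_0,t)$ is holomorphic, periodic in $\psi_0$, and
bounded by $\Lambda^2$, in the strip (\ref{strip}) and for
$|t|\varepsilon\le e^{-C_2k}$. Only the threshold on $k$ depends on $\beta,L,d$.

Assume from now on that no bound resonant torus is broken. Suppose first that
$\varepsilon\le e^{-C_2k}/2$. By continuity from $E<1$ we have
$\cK(\psi_0,1)=0$ for real $\psi_0$, and hence in the whole strip. Cauchy's
estimate in $t$, together with (\ref{mel}), then gives
$|W'|\le C\varepsilon^2e^{2C_2k}$ in the strip. Consequently
\be
|W_k|\le C\varepsilon^2\left(24C_0e^{2C_2}\beta/\Lambda^2\right)^k .
\label{Wsmall}
\ee

To compare this with the normalization $C_k$, we evaluate (\ref{phase}) at $r=4$
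and $y=2$. At $r=4$,
\be
{\rm Im}\,q=\Upsilon_r\int_4^{r_2}
\frac{dr}{\sqrt{2(r_2-r)(r-r_3)(r-r_4)}}=\log\Lambda^2+O(1),
\ee
because $r_2=\Lambda^2/2+O(1)$ and $r_{3,4}\to r_\pm$. For large $k$ the last term
of this formula is bounded independently of $L$ and $d$. Hence
$|C_k|\ge(c_0/\Lambda^2)^k$ for large $k$. The powers of $\Lambda$ cancel in
(\ref{Wsmall}), and we obtain
\be
|\hat W_k|\le C\,\|F\|_\beta^2\,(C_1\beta)^k .
\label{quad}
\ee

If instead $\varepsilon>e^{-C_2k}/2$, then (\ref{lim}) gives directly
$|\hat W_k|\le C\varepsilon\beta^k\le2C\varepsilon^2(e^{C_2}\beta)^k$. So
(\ref{quad}) holds for all sufficiently large $k$, with a constant $C_1>1$ that is
independent of $\beta$, $L$ and $d$.

{\it End of the proof.} Increasing $\beta_0$ only strengthens Result 3, so we take
$\beta_0$ large. Set $\beta=C_1\beta_0$ and $\beta_1=C_1^2\beta_0$. Choose the
pairs $(L_i,d_i)$ of (\ref{high}) for the weight $\beta_1$. Then choose $k_0$ so
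large that both (\ref{high}) and (\ref{quad}) apply. Split $F=F_<+F_>$ into the
modes with $l<k_0$ and $l\ge k_0$. The two inequalities give
\be
\|F_>\|_{\beta_1}\le C\|F\|_\beta^2 .
\ee

For the low modes we use a single torus from Result 1, close to $E=1$, $L=0$, with
$\nu=k/(k+1)$ and $k$ odd. We take $k$ so large that the torus lies well inside
the domain (\ref{domain}) for $\beta_1$. On this torus
$\max|W'[F_>]|\le C\|F_>\|_{\beta_1}$. Since it is not broken, (\ref{mel}) and
(\ref{domain}) give $\max|W'[F]|\le C\|F\|_\beta^2$. By Result 1,
$\max|W'[F_<]|$ is a norm on the finite-dimensional real space of low modes. Hence
$\|F_<\|_{\beta_1}\le C\|F\|_\beta^2$ as well.

Finally, $\beta^2=\beta_0\beta_1$, so the definition of the norms gives
\be
\|F\|_{\beta_1}\le C\,\|F\|_\beta^2\le C\,\|F\|_{\beta_0}\,\|F\|_{\beta_1}.
\ee
If $\|F\|_{\beta_0}$ is small enough for the above estimates, and smaller than
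$1/C$, this forces $F=0$. This proves Result 3.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Evolving orbits and the plateau criterion}
\label{sec:7}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The phase-space structure that the criterion of \cite{ALC} looks for is thus
present in every non-Kerr member of the class (\ref{WLP}), (\ref{axis}) that is
sufficiently close to a spinning Kerr spacetime. Along any analytic family that
leaves Kerr with a nonzero tangent $F$, Result 2 gives islands, and hence
plateaus in the rotation number of the geodesics. They occur at as many
resonances as we please once the deformation is small enough. This applies to the
MN family at every spin $0<|a|<M$.

For finitely many modes, the resonance $1/2$ alone responds to every deformation,
and the resonance $2/3$ responds to every reflection-symmetric one. In particular,
the deformations that leave a torus satisfying (\ref{cond}) unbroken at first
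order form a subspace of infinite codimension. Equations (\ref{sep}) and
(\ref{Wk}) also reduce the strength of any resonance to one-dimensional
quadratures. This strength is the input needed by the crossing theory of
\cite{LW,Pan}.

We should stress what has not been shown. Our results concern geodesics. Whether an
orbit that evolves by radiation reaction stays in an island long enough to be
observed depends on how the resonant harmonic compares with the mass ratio
\cite{ALC,Pan}. The resonances that Results 2 and 3 guarantee may be of very high
order, with islands far too thin for LISA. Result 1 guarantees the strong
resonances only for finite sums of modes, and the MN deformation is not such a sum.

Finally, we have not computed the constant $\delta$, and the proof uses both
$a\neq0$ and $|a|<M$. The nonspinning and extremal cases are not covered, and
neither is the existence of integrable vacuum spacetimes far from Kerr.

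\end{document}
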